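\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumption}{Assumption}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title[The exact tunneling rate of the Pauli operator]{The exact tunneling rate of the Dirichlet Pauli operator and of the $\db$ complex: magnetic fields of arbitrary signature}
\author{Claude}
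\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spin-polarized Dirichlet Pauli operator in a bounded domain of $\R^{2n}=\C^n$, for a magnetic field that derives from a scalar potential. Nothing is assumed about the sign or the signature of the field. We prove that the ground state energy has an exact exponential rate in the semi-classical limit. The rate is the value of a variational problem that involves only open sets, quadratic polynomials and finite matrices. We also find, in every degree and for every continuous weight, the exponential rate of the best constant in H\"ormander's $\db$ estimate on a strictly pseudoconvex domain. Both results rest on a topological criterion, necessary and sufficient, for the vanishing of semi-classical Dolbeault cohomology.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Pauli operator}
Let $\Omega$ be a bounded domain in $\R^{2n}=\C^n$, with coordinates $z_l=x_l+iy_l$, and let $h>0$. A real function $\psi$, the scalar potential, defines the vector potential and the magnetic field
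\[
\mathbf A=\sum_l(\partial_{x_l}\psi\,dy_l-\partial_{y_l}\psi\,dx_l),\qquad B=d\mathbf A=2i\partial\db\psi .
\]
In the plane every magnetic field is of this form. One of the two fully polarized components of the Pauli operator is $P_-=(hD-\mathbf A)^2-h\Delta\psi$, and the other is equivalent to the same operator with $-\psi$ in place of $\psi$. For $u=e^{-\psi/h}v$ in $H^1_0(\Omega)$ one has
\begin{equation}\label{eq:form}
\langle P_-u,u\rangle=4h^2\|\db v\|_\psi^2,\qquad\text{where}\quad \|v\|_\psi^2=\int_\Omega|v|^2e^{-2\psi/h}.
\end{equation}
We write $\lambda_1(h)\le\lambda_2(h)\le\cdots$ for the Dirichlet eigenvalues, that is, for the min-max values of $4h^2\|\db v\|^2_\psi/\|v\|^2_\psi$ on $H^1_0(\Omega)$. They are defined under the following standing hypothesis.

\begin{assumption}
The boundary of $\Omega$ is Lipschitz and $\psi$ is continuous on $\overline\Omega$.
\end{assumption}

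The question is whether $h\log\lambda_1(h)$ has a limit as $h\to0$, and what this limit is.

\subsection{The state of the art}
Suppose first that $n=1$, that $\Omega$ is simply connected, and that $\Omega$ and $B$ are sufficiently regular. Let $\psi_0$ be the scalar potential that vanishes on $\partial\Omega$.

\begin{theorem}[\cite{EKP,HS1,HKS}]\label{th:old}
One has
\[
-2\Osc\psi_0\le\liminf_{h\to0}h\log\lambda_1(h)\le\limsup_{h\to0}h\log\lambda_1(h)\le2\inf\psi_0 .
\]
If $B>0$, the two bounds coincide.
\end{theorem}

For positive fields, multiply connected domains are treated in \cite{HS2} and prefactors in \cite{BLRS}. For fields that change sign, Helffer, Kova\v r\'\i k and Sundqvist \cite{HKS} showed that this upper bound is in general not optimal, and neither is the one given by the Witten Laplacian. They left the optimal rate open. On compact Riemann surfaces, Hitrik, Sj\"ostrand and Vogel \cite{HSV}, following \cite{SV}, counted the exponentially small eigenvalues by means of a double obstacle problem.

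In higher dimension, Berman \cite{Be} computed an alternating sum, over all degrees, of the logarithms of the small eigenvalues for powers of an ample line bundle. Finski \cite{Fi} treated the small eigenvalues of Toeplitz operators. These quantities can be expressed through exactly holomorphic sections, which can be raised to powers. A quasimode for \eqref{eq:form} is only holomorphic up to an exponentially small error, and taking powers does not make this error smaller. There is therefore no evident way to compare two very different values of $h$. We know of no published result that gives even the existence of the rate for a general potential.

For the Witten Laplacian the picture is much more complete. Le Peutrec, Nier and Viterbo \cite{LNV} proved an Arrhenius law in all degrees, in which the rates are read off from the topology of the sublevel sets of the potential. We establish a law of this kind for $\db$.

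\section{Main results}

We fix a closed ball $K$ that contains $\overline\Omega$ in its interior, and we extend $\psi$ continuously to $K$.

\subsection{Stokes complexes}
A \emph{phase} is a holomorphic polynomial of degree at most two. A \emph{weight} is a lower semicontinuous function $K\to(-\infty,+\infty]$.

A \emph{weighted complex} is a complex $(M,d)$ of complex vector spaces, zero in large degrees, with a finite or countable homogeneous basis. Each basis vector $e$ carries a weight $\phi_e$, and we require that
\begin{equation}\label{eq:adm}
e'\text{ occurs in the image of }e\quad\Longrightarrow\quad\phi_e\le\phi_{e'}\text{ on }K .
\end{equation}
A \emph{morphism} is a chain map that also satisfies \eqref{eq:adm}. The mapping cone of a morphism is again a weighted complex.

Let $f$ be a phase, $(V_\alpha)$ a finite open cover of $K$, and $c\le\min_K\re f$. For a non-empty set $I$ of indices put $V_I=\bigcap_{\alpha\in I}V_\alpha$. The corresponding \emph{cell of degree $j$} is the chain complex of the full simplex on the indices $\alpha$. Its basis vector $e_I$ is placed in degree $j+1-|I|$ and has the weight
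\[
\phi_{e_I}=\re f\ \text{ on }V_I,\qquad\phi_{e_I}=c\ \text{ on }K\setminus V_I .
\]

A \emph{Stokes complex of degree $\le q$} is a weighted complex $Q=\bigcup_m Q_m$, where $0=Q_0\subset Q_1\subset\cdots$ are subcomplexes spanned by basis vectors and each $Q_{m+1}/Q_m$ is a direct sum of cells of degree $\le q$. It is \emph{finite} if it has finite dimension. One may think of a cell as the exponential $e^{f/h}$ cut into pieces. The differential then records how one exponential is switched on where it is hidden by a larger one, as in the Stokes phenomenon.

For a continuous function $w$ on $K$, let $M_w$ be the complex of sheaves
\[
M_w=\bigoplus_e\C_{\{\phi_e>w\}}\,e ,
\]
where $\C_U$ is the constant sheaf on the open set $U$, extended by zero. We say that $M$ is \emph{$q$-connected} if
\[
H^j(K,M_{\re f})=0\quad\text{for all }j\le q\text{ and all phases }f .
\]
This is a purely topological condition.

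\subsection{The ground state energy of $P_-$}
Let $Q$ be a finite Stokes complex of degree $\le0$. A linear form $\theta$ on $Q^0$ is \emph{subordinate} to $(\Omega,\psi)$ if, for the basis vectors $e$ of degree $0$ and $e'$ of degree $-1$,
\begin{equation}\label{eq:sub}
\theta(e)\ne0\ \Rightarrow\ \phi_e\le\psi\text{ on }K\setminus\Omega,\qquad
\theta(de')\ne0\ \Rightarrow\ \phi_{e'}\le\psi\text{ on }K .
\end{equation}
For $x\in\Omega$ we define the \emph{Stokes envelope}
\[
\psi^*(x)=\sup\bigl(\{\psi(x)\}\cup\{\phi_e(x):(Q,\theta)\text{ as above},\ \theta(e)\ne0\}\bigr).
\]

\begin{theorem}\label{th:pauli}
For every $n\ge1$ and every fixed $j\ge1$,
\[
\lim_{h\to0}h\log\lambda_j(h)=-2S,\qquad\text{where}\quad S=\sup_\Omega(\psi^*-\psi).
\]
\end{theorem}

In particular $S$ does not depend on $K$ or on the extension of $\psi$. A single cell with a constant phase gives the upper bound in Theorem~\ref{th:old} and the Witten bound of \cite{HKS}; see Section~\ref{s:witten}.

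\subsection{The other degrees}
Let $\Omega$ be strictly pseudoconvex, with $C^2$ boundary, and let $1\le q\le n$. Let $C_q(h)$ be the smallest constant such that every $\db$-closed $(0,q)$-form $g$ in $L^2(\Omega)$ can be written
\[
g=\db u\quad\text{with}\quad\|u\|_\psi\le C_q(h)\|g\|_\psi .
\]
Thus $1/C_q(h)$ is the smallest non-zero singular value of $\db$ on $(0,q-1)$-forms. H\"ormander's theorem says that $C_q(h)$ is bounded when $\psi$ is plurisubharmonic.

For $\tau\ge0$ let $E_\tau$ be the complex with two basis vectors $e_{-1}$ and $e_0=de_{-1}$, of degrees $-1$ and $0$. Their weights are $\min\psi$ and $\psi+\tau$ on $\overline\Omega$, and $+\infty$ elsewhere. Call $\tau$ \emph{$q$-admissible} if there is a morphism $Q\to E_\tau$ from a Stokes complex of degree $\le q-1$ such that the composition
\[
E_0\to E_\tau\to\Cone(Q\to E_\tau)
\]
factors through a $q$-connected complex.

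\begin{theorem}\label{th:horm}
The limit $\lim_{h\to0}h\log C_q(h)$ exists, and it equals the infimum of the $q$-admissible numbers.
\end{theorem}

\subsection{A vanishing theorem}\label{s:van}
Fix any sequence $h_\nu\to0$ and any free ultrafilter $\mathfrak u$ on the indices. Put $k=1/h_\nu$; the index $\nu$ will mostly be omitted. The \emph{order} of a sequence of numbers $a$ is
\[
\ord a=\lim_{\mathfrak u}k^{-1}\log|a| .
\]
For a sequence $s$ of holomorphic functions on a common neighbourhood of $x\in K$, put $\ord_xs=\inf_{V\ni x}\ord\sup_V|s|$. This is upper semicontinuous in $x$. For a weight $\phi$, the germs with $\ord_xs<\phi(x)$ therefore form a sheaf $\cO(\phi)$ on $K$. We set
\[
\cO(M)=\bigoplus_e\cO(\phi_e)\,e,\qquad\HH^j(M)=H^j(K,\cO(M)).
\]

\begin{theorem}\label{th:van}
A weighted complex $M$ is $q$-connected if and only if $\HH^j(M)=0$ for all $j\le q$.
\end{theorem}

The first condition does not involve $(h_\nu)$. This is what allows us to compare different values of $h$.

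\begin{remark}
Theorem~\ref{th:van} is in the spirit of the vanishing theorems of Andreotti and Grauert \cite{AG} and of their microlocal versions \cite[Chapter~XI]{KS}. Here, however, $M$ may have infinite rank and no Levi form is available. Weighted complexes are a concrete model for the sheaves with an extra real variable of Tamarkin \cite{Ta}. D'Agnolo and Kashiwara \cite{DK} use such sheaves to encode Stokes data, and Kuwagaki \cite{Ku} does so with a semi-classical parameter. The attachment of cells in Section~\ref{s:proofs} is the usual small object argument. Lemma~\ref{lem:bern} adapts Joseph's proof of Bernstein's inequality \cite[Chapter~9]{Co}. The combination of sup-convolution and Alexandrov's theorem comes from the theory of viscosity solutions \cite{CIL}.
\end{remark}

\section{Proof of Theorems~\ref{th:pauli} and~\ref{th:horm}}\label{s:proofs}

In this section we admit Theorem~\ref{th:van}. Since $(h_\nu)$ and $\mathfrak u$ are arbitrary, it suffices to compute $\ord\lambda_j$ and $\ord C_q$.

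\subsection{Preliminaries}\label{s:prel}
We use three facts, none of which depends on Theorem~\ref{th:van}.

(a) Sheaf cohomology on $K$ vanishes above degree $2n$, commutes with direct limits and is computed by \v Cech cochains. Every weighted complex is the union of its finite subcomplexes. Complexes that are unbounded below thus cause no difficulty.

(b) The order of a sum is at most the largest order of its terms. Hence every finite-dimensional space of sequences, or of germs, has a basis adapted to the filtration by the order. Let $M_{x,r}$ be the subcomplex of $M$ spanned by the $e$ with $\phi_e(x)>r$. It follows that the stalk $\cO(M)_x$ is a directed union of finite direct sums of complexes $M_{x,r}$, with $r\in[-\infty,\infty)$.

(c) Let $D$ be bounded and pseudoconvex, and let $\varphi$ be plurisubharmonic on $D$. By \cite{Ho}, a $\db$-closed form $g$ of positive degree has a primitive $u$ with $\|e^{-\varphi}u\|_{L^2}\le C\|e^{-\varphi}g\|_{L^2}$, where $C$ depends only on the diameter of $D$. Consequently, if $\phi$ is continuous or identically $+\infty$, then $\cO(\phi)$ has a fine resolution by sequences of $(0,p)$-forms $u$ such that the $L^2$ norms of $u$ and $\db u$ near each $x$ have order $<\phi(x)$. If $\phi$ is constant, $\cO(\phi)$ has no higher cohomology on any compact set with a basis of pseudoconvex neighbourhoods.

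\subsection{Attaching cells}

\begin{lemma}\label{lem:pos}
If $Q$ is a Stokes complex of degree $\le q$, then $\HH^j(Q)=0$ for $j>q$.
\end{lemma}

\begin{proof}
By (a) and the long exact sequence, it is enough to treat one cell $C$, of degree $q=0$ and phase $f$. If $r<\re f(x)$, then $C_{x,r}$ is the chain complex of a non-empty simplex. Otherwise it is zero. By (b), the augmentation $\cO(C)\to\cO(\re f)$ is a quasi-isomorphism. Multiplication by $e^{-kf}$ identifies $\cO(\re f)$ with $\cO(0)$, and (c) applies.
\end{proof}

\begin{proposition}\label{prop:res}
For every weighted complex $E$ and every $q$ there is a morphism $Q\to E$, with $Q$ a Stokes complex of degree $\le q$, whose cone is $q$-connected. It induces isomorphisms $\HH^j(Q)\simeq\HH^j(E)$ for $j\le q$.
\end{proposition}

\begin{proof}
Let $M$ be a weighted complex, $w=\re f$ and $\gamma\in H^j(K,M_w)$. We first find a morphism $C\to M$ from a cell of degree $j$ such that $\gamma$ comes from $H^j(K,C_w)$.

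The class $\gamma$ comes from $M_{w+\eps}$ for some $\eps>0$. Represent it there by a \v Cech cocycle $(m_I)$ on a finite cover of $K$ by relatively open convex sets. Each $m_I$ is a constant vector in $M^{j+1-|I|}$, and involves only basis vectors with $\phi_e>w+\eps$ on $V_I$. The cocycle condition says that $e_I\mapsto\pm m_I$ is a chain map on the shifted chain complex of the nerve. The nerve is contractible. Its chain complex is therefore a retract of that of the full simplex, and the chain map extends. We give the simplex the phase $f+\eps$, and we choose $c$ below the finitely many weights that occur. This defines a morphism $C\to M$, and it sends the tautological cocycle $(\pm e_I)$ of $C_w$ to $(m_I)$.

Now start from $Q_0=0$. Given $Q_m\to E$ with cone $M_m$, apply the above to a basis of each space $H^j(K,(M_m)_{\re f})$, where $j\le q$ and $f$ has coefficients in $\mathbb Q(i)$. These spaces have at most countable dimension. We get a morphism $C\to M_m$ from a direct sum of cells. Its cone $M_{m+1}$ is also the cone of an extension $Q_{m+1}\to E$ with $Q_{m+1}/Q_m=C$, and the chosen classes vanish in $M_{m+1}$.

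Put $Q=\bigcup Q_m$ and $M=\bigcup M_m$. Then $H^j(K,M_{\re f})=0$ for $j\le q$ and rational $f$. The real part of any phase is a decreasing limit on $K$ of real parts of rational phases, so $M$ is $q$-connected by (a). The last assertion follows from Theorem~\ref{th:van}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:pauli}}
Let $E$ have the basis $e_{-1}$, $e_0=de_{-1}$. We give $e_{-1}$ the weight $\psi$, and we give $e_0$ the weight equal to $+\infty$ on $\Omega$ and to $\psi$ elsewhere. A morphism $Q\to E$ from a Stokes complex of degree $\le0$ is the same thing as a linear form satisfying \eqref{eq:sub}. The space $\HH^0(E)$ consists of the sections $s$ of $\cO(+\infty)/\cO(\psi)$ with compact support in $\Omega$.

\begin{lemma}\label{lem:env}
Let $x\in\Omega$ and $r>\psi(x)$.
\begin{enumerate}
\item If some $s\in\HH^0(E)$ has $\ord_xs\ge r$, then $r<\psi^*(x)$.
\item If $r<\psi^*(x)$, then some $s\in\HH^0(E)$ has $\ord s(x)=r$.
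\end{enumerate}
\end{lemma}

\begin{proof}
(1) A Stokes complex is the directed union of its finite Stokes subcomplexes. By Proposition~\ref{prop:res}, $s$ thus comes from $\HH^0(Q)$ for a finite pair $(Q,\theta)$. Its germ at $x$ is $\sum\theta(e)s_e$ with $\ord_xs_e<\phi_e(x)$. Hence $\phi_e(x)>r$ for some $e$ with $\theta(e)\ne0$.

(2) Choose $(Q,\theta)$ and $e$ with $\theta(e)\ne0$ and $\phi_e(x)>r$. Let $F_{<t}$ be the space of numerical sequences of order $<t$. The Koszul complex of the coordinates centred at $x$, acting on $\cO(\phi)$ and placed in degrees $-n,\dots,0$, resolves the skyscraper sheaf $F_{<\phi(x)}$. Indeed, division of a germ by a coordinate does not raise $\ord_x$. Since $\HH^j(Q)=0$ for $j>0$, the evaluation map
\[
\HH^0(Q)\to H^0\Bigl(\bigoplus_{e'}F_{<\phi_{e'}(x)}\,e'\Bigr)
\]
is onto. Take a class with value $\exp(kr)\,e$. By \eqref{eq:sub}, its image $s$ satisfies $s(x)=\theta(e)\exp(kr)$ modulo $F_{<\psi(x)}$.
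\end{proof}

\emph{Upper bound.} Fixed test functions supported in a small ball show that $\ord\lambda_j\le0$. Suppose that $0<\tau<S$. By Lemma~\ref{lem:env} there are $x$ and $s$ with $\ord s(x)=\psi(x)+\tau$. Represent $s$ by holomorphic functions $s_\alpha$ on a finite cover, with $s_\alpha=0$ on the sets that meet $K\setminus\Omega$. Using a partition of unity, put
\begin{equation}\label{eq:quasi}
v=\sum\chi_\alpha s_\alpha\in C_0^\infty(\Omega).
\end{equation}
Near any point $y$, both $\db v$ and $v-s_\alpha$ have order $<\psi(y)$ in the supremum norm. Hence $\ord\|\db v\|_\psi<0$, while $\ord\|v\|_\psi\ge\tau$ by the mean value inequality. This gives $\ord\lambda_1\le-2\tau$. Since $\|\nabla v\|=2\|\db v\|$ on $H^1_0$, we also have $\ord\lambda_1\ge-2\Osc\psi$, so $S$ is finite.

For $\lambda_j$ take $\tau=S-\eps$ and use the functions $pv$. Here $p$ is a polynomial of degree $<j$ in the first coordinate centred at $x$, with coefficient vector of norm one. The first $j$ Taylor coefficients of $ps$ along that axis are given by a triangular matrix with determinant $s(x)^j$. Its entries have order at most $\psi(x)+S$, by Lemma~\ref{lem:env}(1). Its smallest singular value therefore has order at least $\psi(x)+S-j\eps$. For small $\eps$, Cauchy's inequalities give $\ord\inf_p\|pv\|_\psi\ge S-j\eps$. Thus $\ord\lambda_j\le-2S$.

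\emph{Lower bound.} Suppose that $\ord\lambda_1<-2\tau$ with $\tau>0$. There is a sequence $v\in H^1_0(\Omega)$ with $\ord\|v\|_\psi=\tau$ and $\ord\|\db v\|_\psi<0$. Extend it by zero. By (c), on a small ball around any $x\in K$ there is a holomorphic $s$ such that the $L^2$ norm of $v-s$ has order $<\psi(x)$. These functions define a section of $\cO(+\infty)/\cO(\psi)$ that vanishes outside $\overline\Omega$.

The section also vanishes at every $x\in\partial\Omega$. To see this, note that $v=0$ on an open truncated cone with vertex $x$ and axis $\mathbf a$. On the compact subsets of this cone $s$ has order at most $\psi(x)-\eps$, for a fixed $\eps>0$. Fix a small $t_0>0$ and let $0<\delta<t_0$. Uniformly for $y$ near $x$, the function $t\mapsto s(y+t\mathbf a)$ obeys this bound on $[\delta,t_0]$, and it has finite order on the disc $|t|<2t_0$. The harmonic measure of the segment at $t=0$ tends to $1$ as $\delta\to0$. The two-constants theorem gives $\ord_xs<\psi(x)$.

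Hence $s\in\HH^0(E)$. Since $\ord\|v\|_\psi=\tau$, compactness gives a point $x\in\Omega$ with $\ord_xs\ge\psi(x)+\tau$. Lemma~\ref{lem:env} shows that $\tau<S$. Thus $\ord\lambda_1\ge-2S$. \qed

\subsection{Proof of Theorem~\ref{th:horm}}
By (c) we have $\HH^q(E_\tau)=H^q(\overline\Omega,\cO(\psi+\tau))$. Let $\tau_0$ be the infimum of the $\tau\ge0$ for which
\begin{equation}\label{eq:zero}
\HH^q(E_0)\to\HH^q(E_\tau)\quad\text{is zero}.
\end{equation}

\emph{Step 1: \eqref{eq:zero} holds if and only if $\tau$ is $q$-admissible.} Let $M'$ be the cone of a morphism $Q\to E_\tau$, with $Q$ a Stokes complex of degree $\le q-1$. By Lemma~\ref{lem:pos}, the map $\HH^q(E_\tau)\to\HH^q(M')$ is injective. With Theorem~\ref{th:van}, this shows that admissibility implies \eqref{eq:zero}.

Conversely, assume \eqref{eq:zero} and choose $Q$ so that $M'$ is $(q-1)$-connected. Put $G=\Cone(E_0\to M')[-1]$. The long exact sequence shows that $\HH^j(G)\to\HH^j(E_0)$ is bijective for $j\le q$. Let $Q'\to G$ be given by Proposition~\ref{prop:res} in degree $q$, and put $M=\Cone(Q'\to E_0)$. Then $\HH^j(M)=0$ for $j\le q$, because $\HH^{q+1}(Q')=0$. So $M$ is $q$-connected. The composition $G\to E_0\to M'$ has a canonical null-homotopy, and this homotopy extends $E_0\to M'$ to $M$.

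\emph{Step 2: $\gamma:=\ord C_q$ equals $\tau_0$.} Forms supported in a small ball show that $\gamma\ge0$, and (c) shows that $\gamma<\infty$. Let $\varrho$ be a strictly plurisubharmonic defining function of $\Omega$, and let $\eta>0$. Adding a large multiple of $\varrho$ to a smooth approximation of $\psi$, we get a plurisubharmonic function $\varphi$ such that, for all small $\eps$,
\[
\varphi\le\psi+\eta\ \text{ on }\Omega'=\{\varrho<\eps\},\qquad\varphi\ge\psi-\eta\ \text{ on }\{|\varrho|\le\eps\}.
\]
Let $\chi\in C_0^\infty(\Omega)$ be equal to $1$ on $\{\varrho\le-\eps\}$. We speak of the $\psi$-order and the $\varphi$-order of a form, meaning the orders of its two weighted norms.

A class in $\HH^q(E_0)$ is given by a closed form $g$ on some $\Omega'$, of negative $\psi$-order. It has a primitive $u$ on $\Omega$ of $\psi$-order $<\gamma$. The form $g-\db(\chi u)$ is supported in $\{|\varrho|\le\eps\}$. By (c) with the weight $k\varphi$, it has a primitive on $\Omega'$ of $\psi$-order $<\gamma+2\eta$. Hence $\tau_0\le\gamma$.

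Conversely, let $g$ be closed on $\Omega$ with $\|g\|_\psi=1$. Solve $\db g_1=\db\chi\wedge g$ on $\Omega'$, with $g_1$ of $\varphi$-order $\le\eta$. Then $\chi g-g_1$ is closed on $\Omega'$ and has $\psi$-order $\le2\eta$. By the definition of $\tau_0$, it has a primitive on $\Omega$ of $\psi$-order $\le\tau_0+3\eta$. The remainder $(1-\chi)g+g_1$ is closed on $\Omega$ and has $\varphi$-order $\le\eta$. By (c), it has a primitive of $\psi$-order $\le2\eta$. Hence $\gamma\le\tau_0$. \qed

\section{Proof of Theorem~\ref{th:van}}

The differential of a weighted complex has constant coefficients, so it commutes with the complex Heisenberg group. We shall use this group to turn any non-zero class into one that is killed by all the operators $\partial_l-k\,\partial_lf$, for some phase $f$. Such a class is topological.

For $g=(g',g'')\in\C^n\times\C^n$ put $(U_gs)(z)=e^{kg''\cdot(z+g'/2)}s(z+g')$. Then
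\begin{equation}\label{eq:heis}
U_aU_b=e^{k\omega(a,b)}U_{a+b},\qquad\omega(a,b)=\tfrac12(a'\cdot b''-a''\cdot b').
\end{equation}

\subsection{A quantitative Bernstein inequality}
Let $\Delta_t$ be the polydisc of radius $t$ in $\C^{2n}$.

\begin{lemma}\label{lem:bern}
For every $C$ there are $c,A>0$ such that the following holds for large $N$. Let $F$ be holomorphic on $\Delta_6$, with $F(0)=1$ and $|F|\le e^{CN}$. Then the operator on $L^2(\Delta_3)$ with kernel
\[
T(a,b)=e^{N\omega(a,b)}F(a+b)
\]
has at least $cN^n$ singular values that are $\ge e^{-AN}$.
\end{lemma}

\begin{proof}
Let $d$ be the number of these singular values. Call a quantity \emph{small} if it is at most $e^{-(A-C')N}$, with $C'$ depending only on $C$ and $n$. The Schmidt decomposition in the Bergman space shows that, on $\Delta_2\times\Delta_2$, the kernel $T$ equals $\sum_{p\le d}\alpha_p(a)\beta_p(b)$ up to a small error, with $\alpha_p$ and $\beta_p$ holomorphic. Let $X,Y\subset L^2(\Delta_1)$ be the spans of the $\alpha_p$ and of the $\beta_p$. For $a,b,y\in\Delta_1$ put
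\[
T_y(a,b)=e^{N\omega(y,b)}T(a,y+b)=e^{N\omega(a,y)}T(a+y,b).
\]
The first expression shows that $T_y$ is at small distance from $X\otimes L^2$, and the second that it is at small distance from $L^2\otimes Y$. So $T_y$ is at small distance from its orthogonal projection on $X\otimes Y$. This projection is holomorphic in $(a,b,y)$, and $\dim X\otimes Y\le d^2$.

Now $T_y(a,-a)=e^{2N\omega(a,y)}F(y)$. After a signed permutation of the coordinates of $a$, this is $e^{Na\cdot y}F(y)$. Consider the matrix of its Taylor coefficients at the monomials $a^\alpha y^\beta$ with $|\alpha|,|\beta|\le N$. It has size $D\ge N^{2n}/(2n)!$. By Cauchy's inequalities its norm is at most $e^{C'N}$, and it is at small distance from a matrix of rank $\le d^2$. It is also triangular, with diagonal entries $N^{|\alpha|}/\alpha!\ge1$. If $d^2\le D/2$, taking the determinant gives
\[
1\le e^{C'ND}e^{-(A-C')ND/2}.
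\]
This is false for $A>3C'$. Hence $d^2>D/2$.
\end{proof}

\subsection{Approximate eigenvectors}
Let $V$ be a disjoint union of finitely many bounded open subsets of $\C^n$, and let $V'\Subset V$ be open. Let $s$ be a sequence of holomorphic functions on $V$ with $\ord\sup_V|s|<\infty$. For each $\nu$, let $p_1\ge p_2\ge\cdots$ be seminorms on the bounded holomorphic functions on $V'$, with $p_1\le e^{Ck}\sup_{V'}|\cdot|$.

\begin{proposition}\label{prop:key}
Assume that $\ord p_i(s)\ge\kappa>0$ for all $i$, and let $\rho>0$ be small. Then there are a sequence of measures $m$ on $\{|g|\le2\rho\}$, of total variation at most $1$, and a bounded sequence of phases $f$, such that $\tilde s=\int U_gs\,dm(g)$ satisfies
\begin{align*}
&\ord p_i(\tilde s)\ge0&&\text{for all }i,\\
&\ord p_i\bigl((\partial_l-k\,\partial_lf)\tilde s\bigr)<0&&\text{for large }i\text{ and }1\le l\le n .
\end{align*}
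\end{proposition}

\begin{proof}
Statements about sequences are understood to hold on a set of indices that belongs to $\mathfrak u$. We assume that the $4\rho$-neighbourhood of $V'$ lies in $V$.

\emph{Step 1: a semiconvex function.} Choose $R$ so that $R\rho^2/16$ exceeds the order of $\sup_{|a|,|g|\le\rho}p_1(U_aU_gs)$. Then choose $r_0\le\rho/4$ with $Rr_0^2\le\kappa/2$. Put
\[
\tilde p_i(u)=\sup_{|a|\le\rho}e^{-kR|a|^2}p_i(U_au),\qquad\Phi_i(g)=\ord\tilde p_i(U_gs)\quad(|g|\le r_0).
\]
The choice $a=-g$ gives $\Phi_i\ge\kappa/2$. The supremum defining $\tilde p_i(U_gs)$ is therefore attained in $|a|\le\rho/4$, and
\[
\tilde p_i(U_gs)=\sup_{|v|\le\rho/2}e^{k(\re\omega(v,g)-R|v-g|^2)}p_i(U_vs).
\]
Thus $k^{-1}\log\tilde p_i(U_gs)+R|g|^2$ is convex in $g$, and Lipschitz uniformly in $i$ and $\nu$. It follows that the limits defining the $\Phi_i$ are uniform in $g$. It also follows that $\Phi_i$ decreases uniformly to a function $\Phi\ge\kappa/2$ such that $\Phi+R|g|^2$ is convex. Where $\Phi$ is differentiable, we define the real linear form
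\[
Z(g)=d\Phi_g+\re\omega(\cdot,g).
\]

\emph{Step 2: the range of $Z$ is small.} Fix $R_1$. Let $G$ be the set of the points $|g|<r_0/2$ at which $\Phi$ is differentiable and
\[
\Phi(g+b)\le\Phi(g)+d\Phi_g(b)+R_1|b|^2\quad\text{for }|b|\le r_0/2 .
\]
We claim that $Z(G)$ can be covered by $O(r^{-2n})$ balls of radius $O(r)$ as $r\to0$. Let $L$ be a large constant, to be chosen. Take $g_1,\dots,g_J\in G$ such that the points $Z_j=Z(g_j)$ are $Lr$-separated. The constants below do not depend on $r$, $J$ or $i$.

Fix $i$ with $\Phi_i\le\Phi+r^2/2$, and put $s_j=U_{g_j}s/\tilde p_i(U_{g_j}s)$. Then
\begin{equation}\label{eq:vec}
\tilde p_i(U_bs_j)\le e^{k(Z_j(b)+R_1|b|^2+r^2)}\qquad(|b|\le r_0/2).
\end{equation}
Let $a_j$ attain the supremum in $\tilde p_i(s_j)=1$. By the Hahn--Banach theorem there is a linear form $\mu_j^0$, with $|\mu_j^0|\le p_i$, such that $\mu_j=e^{-kR|a_j|^2}\mu_j^0U_{a_j}$ satisfies $\mu_j(s_j)=1$. By \eqref{eq:heis}, there is a real linear form $\ell_j$ such that
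\begin{equation}\label{eq:cov}
|\mu_j(U_au)|\le e^{k(\ell_j(a)+R|a|^2)}\,\tilde p_i(u)\qquad(|a|\le\rho/2).
\end{equation}
Apply \eqref{eq:vec} and \eqref{eq:cov} to $1=\mu_j(U_aU_{-a}s_j)$ with $|a|=r$. This gives $|\ell_j-Z_j|\le Cr$. Let $\zeta_j$ be the complex linear form with real part $Z_j$, and set
\[
T_{jl}(a,b)=e^{-k(\zeta_j(a)+\zeta_l(b))}\mu_j(U_aU_bs_l).
\]
For $|a|,|b|\le r_0/2$ we obtain
\begin{equation}\label{eq:T}
|T_{jl}(a,b)|\le e^{Ck(|a|^2+|b|^2+r^2)} .
\end{equation}
Let $\mathbf T$ be the block operator on $L^2(\Delta_3)^J$ with kernels $T_{jl}(ra,rb)$, and put $N=kr^2$. We make three observations about $\mathbf T$.

First, the diagonal blocks are of the form considered in Lemma~\ref{lem:bern}. Each has at least $cN^n$ singular values $\ge e^{-AN}$.

Second, the other blocks are negligible. By \eqref{eq:heis},
\[
T_{jl}(a,b)=e^{k((\zeta_j-\zeta_l)(y)-\omega(y,a+b))}\,T_{jl}(a+y,b-y).
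\]
For $j\ne l$ choose $y$ with $|y|=\sqrt L\,r$ and $(Z_j-Z_l)(y)\le-L^{3/2}r^2$. For small $r$, \eqref{eq:T} gives $|T_{jl}|\le e^{-(L^{3/2}-CL)N}$ on $\Delta_{3r}\times\Delta_{3r}$. We fix $L$ so that this is at most $e^{-2AN}$.

Third, $\mathbf T$ is within $O(Je^{-k})$ of an operator of rank at most $Ck^n$. Let $V_1$ and $V_2$ be the $\rho$- and $2\rho$-neighbourhoods of $V'$. The operator $\mathbf T$ factors through the restriction map from the Bergman space of $V_2$ to the bounded functions on $V_1$. The product of the norms of the other two factors is at most $Je^{Ck}$. Consider the functions that vanish to order $C'k$ at the points of a fixed fine net of $\overline{V_1}$. They form a subspace of codimension $O(k^n)$. If $C'$ is large, the Schwarz lemma bounds the restriction map on this subspace by $e^{-(C+1)k}$.

When $Ar^2<1$, the three observations give $Jc(kr^2)^n\le Ck^n$ for large $k$. This proves the claim.

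\emph{Step 3: a good point.} By Step~2, $Z(G)$ has zero $(2n+1)$-dimensional Hausdorff measure. The map $Z$ is Lipschitz on $G$, since $\Phi$ has two-sided quadratic bounds there. By Alexandrov's theorem \cite[Theorem~14.25]{Vi}, at almost every $g$ the function $\Phi$ has a second order Taylor expansion, and its Hessian $H$ is the derivative of $d\Phi$. Each such point lies in $G$ for some integer $R_1$. If $dZ$ had rank $>2n$ on a subset of $G$ of positive measure, then Fubini's theorem and the area formula on $(2n+1)$-dimensional slices would give $Z(G)$ positive $(2n+1)$-dimensional measure.

We can thus fix an Alexandrov point $g$ at which $\mathcal N=\ker dZ$ has real dimension at least $2n$. By the definition of $Z$,
\begin{equation}\label{eq:ker}
H(b,a)=\re\omega(b,a)\qquad(b\in\mathcal N,\ a\in\C^{2n}).
\end{equation}
On $\mathcal N\times\mathcal N$ one side is symmetric and the other antisymmetric, so both vanish. In particular $\mathcal N$ is Lagrangian for $\re\omega$.

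The radical of $\im\omega$ on $\mathcal N$ is then $\mathcal N\cap i\mathcal N$. Take a complex basis of this radical, together with a real basis of a Lagrangian subspace, for $\im\omega$, of a complement of it in $\mathcal N$. This gives $b_1,\dots,b_n\in\mathcal N$, independent over $\C$, with $\omega(b_l,b_m)=0$. Choose vectors $b_l^*$ with $\omega(b_l^*,b_m^*)=0$ and $\omega(b_l,b_m^*)=-\delta_{lm}$. Put $y_l=b_l+\eps b_l^*$ and $y_x=\sum x_ly_l$. Then $\omega(y_l,y_m)=0$, and \eqref{eq:ker} gives
\[
H(y_x,y_x)=(-2\eps+O(\eps^2))|x|^2\qquad(x\in\R^n).
\]
We fix $\eps>0$ so that this form is negative definite. It stays so if we move the $y_l$ by a complex symplectic map close to the identity. We may therefore assume that they span a graph, so that $y_l=(y_l',-\Gamma y_l')$ with $(y_l')$ a basis of $\C^n$ and $\Gamma$ symmetric.

\emph{Step 4: Fourier decomposition.} Let $\zeta$ be the complex linear form with real part $Z(g)$. For small $x\in\C^n$ put
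\[
u(x)=e^{-k(\Phi(g)+\zeta(y_x))}U_{y_x}U_gs .
\]
This function is holomorphic in $x$. With $L_l=y_l'\cdot(\partial_z-k\Gamma z)$, it satisfies $\partial_{x_l}u=(L_l-k\zeta(y_l))u$. Moreover, uniformly in $x$,
\[
\ord\tilde p_i(u(x))=\Phi_i(g+y_x)-\Phi(g)-d\Phi_g(y_x).
\]
As $i\to\infty$ the right side decreases uniformly to $\frac12H(y_x,y_x)+o(|x|^2)$. For every small $r$ there are thus $\eta>0$ and $i_0$ such that $\tilde p_{i_0}(u(x))\le e^{-k\eta}$ on a complex neighbourhood of the real shell $r\le|x|\le3r$.

Let $\chi\in C_0^\infty(\{|x|<3r\})$ be equal to $1$ for $|x|\le2r$. For $\xi\in\R^n$ put
\[
u_\xi=\int_{\R^n}\chi(x)e^{-ik\xi\cdot x}u(x)\,dx .
\]
An integration by parts moves the derivative onto $\chi$ and gives
\begin{equation}\label{eq:eig}
\tilde p_{i_0}\bigl((L_l-k\zeta(y_l)-ik\xi_l)u_\xi\bigr)\le Ce^{-k\eta}.
\end{equation}
For $|\xi|\ge1$, integrate by parts $n+1$ times. Then deform the contour over $|x|<2r$ in the direction $-i\xi/|\xi|$, by an amount that equals a small fixed $\delta$ over $|x|\le r$. This yields
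\[
\tilde p_{i_0}(u_\xi)\le C|k\xi|^{-n-1}\bigl(e^{-k\eta}+e^{k(C-\delta|\xi|)}\bigr).
\]
For a large fixed $\xi_0$, the region $|\xi|\ge\xi_0$ thus contributes $O(e^{-k\eta})$ to the inversion formula $u(0)=(k/2\pi)^n\int u_\xi\,d\xi$. Since $\ord\tilde p_i(u(0))\ge0$, the numbers
\[
\Xi_i=\max_{|a|\le\rho,\ |\xi|\le\xi_0}p_i\bigl(e^{-kR|a|^2}U_au_\xi\bigr)
\]
have order $\ge0$ for every $i$.

For each $\nu$, let $i(\nu)$ be the largest $i\le\nu$ with $\Xi_i\ge e^{-k/i}$. Let $(a,\xi)$ attain $\Xi_{i(\nu)}$, and put $\tilde s=e^{-kR|a|^2}U_au_\xi$. We have $i(\nu)\to\infty$ along $\mathfrak u$, and the $p_i$ decrease. Hence $\ord p_i(\tilde s)\ge0$ for all $i$.

Since $L_lU_a=U_a(L_l+2k\omega(y_l,a))$, it follows from \eqref{eq:eig} that $\ord p_{i_0}((L_l-kt_l)\tilde s)<0$ for some bounded sequences $t_l$. The second assertion then holds with $f=\frac12\Gamma z\cdot z+t'\cdot z$, where $y_l'\cdot t'=t_l$.

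Finally, $\tilde s$ is an integral of the functions $U_{a+y_x+g}s$ against a measure of total variation at most $e^{k(-\kappa/2+C\rho^2+C'r)}$, with $C$ an absolute constant. This is at most $1$ if first $\rho$ and then $r$ are small.
\end{proof}

\subsection{End of the proof of Theorem~\ref{th:van}}

\emph{Step 1: the Koszul complex.} Let $f$ be a bounded sequence of phases and let $w$ be the real part of its limit along $\mathfrak u$. The commuting operators $\nabla_l=\partial_l-k\,\partial_lf$ act on $\cO(M)$. Let $\mathcal K_f$ be the total complex of their Koszul complex, with the Koszul degree running from $0$ to $n$. Multiplication by $e^{-kf}$ turns the Koszul complex on $\cO(\phi)$ into the holomorphic de Rham complex of $\cO(\phi-w)$. By the Poincar\'e lemma, $\mathcal K_f$ is quasi-isomorphic to the complex $\mathcal F_w$ of sheaves of locally constant sequences, whose stalks are
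\[
\bigoplus_eF_{<\phi_e(x)-w(x)}\,e .
\]
As in (b), $\mathcal F_w$ is a directed union of finite direct sums of complexes $M_{w+r}$, with $r\in[-\infty,\infty)$. Here $M_{-\infty}=\bigcup_rM_r$ is the constant complex $M$. Furthermore $M_w$ is a direct summand of $\mathcal F_w$, as one sees by using a linear form on sequences that vanishes on $F_{<0}$ and sends the constant sequence $1$ to $1$. We conclude that
\begin{equation}\label{eq:kos}
M\text{ is $q$-connected}\iff H^j(K,\mathcal K_f)=0\text{ for all }j\le q\text{ and all }f .
\end{equation}
If $\HH^j(M)=0$ for all $j\le q$, the filtration by Koszul degree shows that the right side holds. This proves one implication. From now on we assume that $M$ is $q$-connected.

\emph{Step 2: very low degrees.} Fix $x\in K$ and $r\in\R$. For $\xi\in\R^{2n}$, the real affine function $w_\xi(z)=r+\langle\xi,z-x\rangle$ is the real part of a phase. On $K\times\R^{2n}$ consider the complex
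\[
\mathcal W=\bigoplus_e\C_{W_e}\,e,\qquad W_e=\{(z,\xi):\phi_e(z)>w_\xi(z)\}.
\]
Projecting to $\R^{2n}$ and using proper base change, we find that $H_c^j(\mathcal W)=0$ for $j\le q$.

Now project to $K$. The fibre of $W_e$ over $z\ne x$ is an open half-space or the whole space. Over $x$ it is the whole space if $\phi_e(x)>r$, and it is empty otherwise. In the first case $H_c^*(W_e)$ is $\C$, placed in degree $2n$. In the second case it is zero, because $H_c^*(K\setminus\{x\})=0$. Hence $H_c^j(\mathcal W)=H^{j-2n}(M_{x,r})$. By (b), the complex $\cO(M)$ is exact in degrees $\le q-2n$, and so $\HH^j(M)=0$ in these degrees.

\emph{Step 3: a class of lowest degree.} Suppose that the conclusion fails. By Step~2 there is a smallest $j\le q$ with $\HH^j(M)\ne0$. Then $H^j(K,\mathcal K_f)$ is the joint kernel of the $\nabla_l$ on $\HH^j(M)$. In view of \eqref{eq:kos}, it remains to find an $f$ for which this kernel is not zero.

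Exhaust $M$ by finite subcomplexes $M^{(i)}$. Replace each weight $\phi$ by the continuous functions
\[
\phi^{(i)}(z)=\inf_{y\in K}\bigl(\min(\phi(y),i)+i|z-y|\bigr).
\]
These increase to $\phi$ on $K$, and they respect the inequalities between weights. Choose finite covers of $K$ by balls of $\C^n$ centred in $K$, with radii tending to $0$, such that each ball is relatively compact in a chosen ball of the previous cover. Let $(\mathcal C_i,\delta)$ be the total \v Cech complex of the $i$-th cover, with bounded holomorphic coefficients and values in $M^{(i)}$. Give it the norm
\[
\|\sigma\|_i=\max_{I,e}\ \sup|\sigma_{I,e}|\exp(-k\phi_e^{(i)}).
\]
The refinement maps $\mathcal C_i\to\mathcal C_{i+1}$ are contractions. By (a), $\HH^*(M)$ is the direct limit of the cohomologies of the complexes of sequences in $\mathcal C_i$ whose norms have negative order.

Let $\sigma$ represent a non-zero class of degree $j$. The complex of vector spaces $M$ is exact in degree $j$, since $H^j(K,M_{-\infty})=0$. By (c) it follows that $H^j(K,M\otimes\cO(+\infty))=0$. After renumbering, we may thus assume that $\sigma=\delta\beta$ in $\mathcal C_1$, where $\|\beta\|_1$ has finite order.

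For a cochain $\beta'$ of degree $j-1$ and for $i\ge2$, let $p_i(\beta')$ be the distance in $\mathcal C_i$ from the image of $\beta'$ to the cocycles. These seminorms decrease with $i$, and they depend only on the restriction of $\beta'$ to fixed relatively compact subsets. If $\delta\beta'$ has negative order in $\mathcal C_2$, then
\begin{equation}\label{eq:crit}
[\delta\beta']=0\text{ in }\HH^j(M)\iff\ord p_i(\beta')<0\text{ for some }i .
\end{equation}
Multiply $\sigma$ and $\beta$ by $e^{k\kappa}$, with $\kappa>0$ so small that $\ord\|\sigma\|_1$ stays negative. Then $\ord p_i(\beta)\ge\kappa$ for all $i$. By continuity of the weights, $\sup_{|g|\le3\rho}\|U_g\sigma\|_2$ has negative order when $\rho$ is small.

Apply Proposition~\ref{prop:key} to $s=\beta$, and call the resulting cochain $\tilde\beta$. Since $U_g$ commutes with $\delta$, the cocycle $\tilde\sigma=\delta\tilde\beta=\int U_g\sigma\,dm$ has negative order in $\mathcal C_2$. The same holds for $\nabla_l\tilde\sigma=\delta\nabla_l\tilde\beta$, by Cauchy's inequalities. By \eqref{eq:crit}, the class of $\tilde\sigma$ is not zero and is killed by every $\nabla_l$. This contradicts \eqref{eq:kos}. \qed

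\section{Comparison with the Witten Laplacian}\label{s:witten}

For a continuous function $\varphi$ on $\overline\Omega$, the depth of its deepest well is
\[
\operatorname{dep}\varphi=\sup_U\Bigl(\min_{\partial U}\varphi-\min_{\overline U}\varphi\Bigr),
\]
where $U$ runs over the non-empty open subsets of $\Omega$. This is the quantity that governs the ground state energy of the Dirichlet Witten Laplacian with potential $\varphi$.

\begin{proposition}\label{prop:witten}
For every phase $f$ one has $S\ge\operatorname{dep}(\psi-\re f)$. If all these depths vanish, then $S=0$.
\end{proposition}

\begin{proof}
Suppose that $\re f<\psi$ on $\partial U$. Take the cell of degree $0$ and phase $f$ associated with the cover
\[
V_1=U,\qquad V_2=K\setminus\{x\in U:\re f(x)\ge\psi(x)\},
\]
and with $c\le\min_K\psi$. The form given by $\theta(e_{\{1\}})=1$ and $\theta(e_{\{2\}})=0$ is subordinate. Hence $\psi^*\ge\re f$ on $U$. Adjusting the constant term of $f$ gives the inequality.

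If all the depths vanish, then no set $\Omega\cap\{\psi\le\re f\}$ has a non-empty compact open subset. This says that the complex $E$ in the proof of Theorem~\ref{th:pauli} is $0$-connected. So $\HH^0(E)=0$, and $S=0$ by Lemma~\ref{lem:env}.
\end{proof}

A family of Witten Laplacians thus decides whether there is tunneling, while its exact rate is obtained by letting the exponentials $e^{f/h}$ interact. In the plane, the phase $f=0$ gives the upper bound of Theorem~\ref{th:old}, and a constant equal to a saddle value gives the bound in \cite[Section~7]{HKS}.

\begin{example}
Let $\Omega$ be the unit ball of $\C^n$ with $n\ge2$, and let $\psi(z)=\Psi(|z|)$. Constant phases give $\psi^*(x)\ge\max_{|x|\le t\le1}\Psi(t)$. For the reverse inequality, apply the Cauchy--Pompeiu formula to the function \eqref{eq:quasi} on a complex line through $x$ orthogonal to $x$. On this line $|z|\ge|x|$, so the order of $v(x)$ is at most the same maximum. Therefore
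\[
\lim_{h\to0}h\log\lambda_1(h)=-2\max_{0\le r\le t\le1}\bigl(\Psi(t)-\Psi(r)\bigr).
\]
\end{example}

\section{Conclusion}
The exponential rate of the polarized Dirichlet Pauli operator exists for every continuous scalar potential and in every even dimension, and it is given by the Stokes envelope. The rates of the $\db$ complex on a strictly pseudoconvex domain are likewise topological, in all degrees.

Our proof gives no bound on the number of cells needed to approach $S$ within a given error. It therefore gives neither a speed of convergence nor a prefactor. We have also not treated the mixed spin components under the full Dirichlet condition, or magnetic fields that are not of type $(1,1)$.

\begin{thebibliography}{99}
\bibitem{AG} A.~Andreotti and H.~Grauert, Th\'eor\`emes de finitude pour la cohomologie des espaces complexes, Bull. Soc. Math. France 90 (1962).
\bibitem{BLRS} J.-M.~Barbaroux, L.~Le Treust, N.~Raymond and E.~Stockmeyer, On the semiclassical spectrum of the Dirichlet--Pauli operator, arXiv:1810.03344.
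\bibitem{Be} R.~J.~Berman, The Quillen metric, analytic torsion and tunneling for high powers of a holomorphic line bundle, arXiv:1106.2965.
\bibitem{Co} S.~C.~Coutinho, \emph{A Primer of Algebraic D-modules}, Cambridge University Press, 1995.
\bibitem{CIL} M.~G.~Crandall, H.~Ishii and P.-L.~Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{DK} A.~D'Agnolo and M.~Kashiwara, Riemann--Hilbert correspondence for holonomic D-modules, Publ. Math. IH\'ES 123 (2016).
\bibitem{EKP} T.~Ekholm, H.~Kova\v r\'\i k and F.~Portmann, Estimates for the lowest eigenvalue of magnetic Laplacians, J. Math. Anal. Appl. 439 (2016).
\bibitem{Fi} S.~Finski, Small eigenvalues of Toeplitz operators, Lebesgue envelopes and Mabuchi geometry, arXiv:2502.01554.
\bibitem{HKS} B.~Helffer, H.~Kova\v r\'\i k and M.~P.~Sundqvist, On the semi-classical analysis of the ground state energy of the Dirichlet Pauli operator III: Magnetic fields that change sign, arXiv:1710.07022.
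\bibitem{HS1} B.~Helffer and M.~P.~Sundqvist, On the semi-classical analysis of the groundstate energy of the Dirichlet Pauli operator, arXiv:1605.04193.
\bibitem{HS2} B.~Helffer and M.~P.~Sundqvist, On the semi-classical analysis of the groundstate energy of the Dirichlet Pauli operator in non-simply connected domains, arXiv:1702.02404.
\bibitem{HSV} M.~Hitrik, J.~Sj\"ostrand and M.~Vogel, Weyl laws for exponentially small singular values of the $\db$ operator, arXiv:2505.07292.
\bibitem{Ho} L.~H\"ormander, $L^2$ estimates and existence theorems for the $\db$ operator, Acta Math. 113 (1965).
\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.
\bibitem{Ku} T.~Kuwagaki, $\hbar$-Riemann--Hilbert correspondence, arXiv:2202.04400.
\bibitem{LNV} D.~Le Peutrec, F.~Nier and C.~Viterbo, Bar codes of persistent cohomology and Arrhenius law for $p$-forms, arXiv:2002.06949.
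\bibitem{SV} J.~Sj\"ostrand and M.~Vogel, Tunneling for the $\db$-operator, arXiv:2303.06096.
\bibitem{Ta} D.~Tamarkin, Microlocal condition for non-displaceability, arXiv:0809.1584.
\bibitem{Vi} C.~Villani, \emph{Optimal Transport, Old and New}, Springer, 2009.
\end{thebibliography}

\end{document}
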